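\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}{Problem}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\hh}{{\mathbf h}}
\newcommand{\one}{{\mathbf 1}}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}
\title{A sharp lower bound for tiling a rectangle with squares.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p<q$ be relatively prime. We prove that at least $q/p+\gamma\log p$ squares
are needed to tile a $p\times q$ rectangle, where $\gamma=1.7149\ldots$ is $\pi/2$
divided by Catalan's constant, and that $\gamma$ cannot be increased.
The main step is a proof of Kenyon's conjecture that a planar graph with $m$ edges
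has at most $(1.7916\ldots)^m$ spanning trees.
\end{abstract}

\section{Introduction}
Suppose that all square tiles have the same price, whatever their size, and that you
must cover a $p\times q$ floor, with $p<q$ relatively prime. How small can the bill be?
Kenyon \cite{K1} proved that you need at least $\max\{q/p,\log_2q\}$ tiles, and that
$q/p+C\log p$ tiles of integer size are enough. He asked for the best constants.

Logarithms are natural unless a base is shown. Put
$$\beta=\frac2\pi\Big(1-\frac1{3^2}+\frac1{5^2}-\cdots\Big)=0.58312\ldots,\qquad
\gamma=\frac1\beta=1.7149\ldots.$$
We find the best constant in the lower bound:

\begin{thm}\label{main}
If $p<q$ are relatively prime, every square tiling of a $p\times q$ rectangle has at least
$$\frac qp+\gamma\log p$$
tiles. Conversely, for each $\epsilon>0$ there are infinitely many $p$, each with a residue
class prime to $p$, such that for all $q>p$ in this class the rectangle can be tiled by at most
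$q/p+(\gamma+\epsilon)\log p$ squares of integer size.
\end{thm}

\noindent{\bf Remark.} The lower bound allows tiles of any real size. Since
$x\geq\gamma\log x$, it is always at least $\gamma\log q=(1.1886\ldots)\log_2q$.
\medskip

The best constant previously known in front of $\log q$ appears to be $1.641\ldots$.
It comes from combining Kenyon's argument with Stoimenow's bound $1.8393^m$ for the number of
spanning trees of a planar graph with $m$ edges \cite{St}. For other approaches to the tiling
problem see Walters \cite{Wa}, who also treats higher dimensions, and Perrier \cite{Pe}.
Chan, Kontorovich and Pak \cite{ChKP} solve the analogous problem for resistances of simple
planar graphs up to a constant factor.

One might hope that $\gamma$ is also the right constant in the upper bound. It is not:

\begin{thm}\label{most}
There is an $\eta>0$ such that only $O(Q^{1/5})$ of the relatively prime pairs $p<q\leq Q$
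give a rectangle which can be tiled by at most $(\gamma+\eta)\log q$ squares.
\end{thm}

Considering the pairs with $q<2p$, we see that Kenyon's constant $C$ must be at least
$\gamma+\eta$. We do not determine its best value.

Both theorems rest on an inequality for electrical networks. If $G$ is a finite connected graph
with conductances $c_e>0$, let $\kappa(G)$ be the sum, over the spanning trees of $G$, of the
product of the conductances in the tree. Loops and multiple edges are allowed. Let
$$F(c)=\frac2\pi\int_0^c\frac{\arctan x}{x}\,dx.$$

\begin{thm}\label{trees}
If $G$ is planar then $\log\kappa(G)\leq\sum_eF(c_e)$. In particular a planar graph with $m$
edges has at most $e^{\beta m}=(1.7916\ldots)^m$ spanning trees.
\end{thm}

Large square grids have $e^{(\beta+o(1))m}$ spanning trees \cite{BP}, so this settles the planar
case of Problem 2 of \cite{K1}. The second statement is known as Kenyon's conjecture
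\cite{CKP,CK}. Champanerkar, Kofman and Purcell \cite{CKP} showed it to be equivalent to their
conjecture that a non-split link with crossing number $m$ has determinant at most
$\exp(mv_{\rm oct}/2\pi)$, where $v_{\rm oct}$ is the volume of the regular ideal octahedron.
The sum $\sum F(c_e)$ is the expression which Kenyon \cite{K2} found for the logarithm of the
determinant of the Laplacian on a periodic isoradial graph.

We derive Theorems \ref{main} and \ref{most} from Theorem \ref{trees} in Sections
\ref{lower}--\ref{typical}. Sections \ref{heights}--\ref{final}, which can be read
independently, prove Theorem \ref{trees}.

\section{The lower bound.}\label{lower}
The function $F$ is concave, and
\begin{equation}\label{Fprop}
F(1)=\beta,\qquad 0<F(c)\leq\frac{2c}\pi,\qquad F(c)-F(1/c)=\log c.
\end{equation}
Define the {\bf defect} of a connected network to be
$$\delta(G)=\sum_eF(c_e)-\log\kappa(G).$$
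Theorem \ref{trees} says that planar networks have nonnegative defect.

Take a tiling by $m$ squares of the rectangle of width $p$ and height $q$. Its network $G$
\cite{BSST} has a vertex for each maximal horizontal segment made of sides of tiles.
Each tile gives an edge of conductance $1$ between the segments which contain its top and its
bottom. This network is planar, and the effective resistance between the top $a$ and the bottom
$b$ of the rectangle is
\begin{equation}\label{kirch}
\frac qp=\frac{\kappa(G_{ab})}{\kappa(G)},
\end{equation}
where $G_{ab}$ is $G$ with $a$ and $b$ identified. Hence $\kappa(G)\geq p$, and
$\beta m\geq\delta(G)+\log p$. It remains to show that
\begin{equation}\label{long}
\delta(G)\geq\beta q/p.
\end{equation}
We will do this by applying Theorem \ref{trees} to a larger network, in which pieces of lattice
are attached to the sides of $G$.

Scale the tiling to have width $1$. Let $s_1,\ldots,s_\nu\in(0,1]$ be the sizes of the tiles
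along the left side, from the bottom up, so that $\sum s_j=q/p$. Extend this sequence
periodically and put $\phi_j=\arctan s_j$. For the edge $e$ of $\Z^2$ with midpoint $(x,y)$ let
$$\phi_e=\tfrac12\big(\phi_{y+x+1/2}+\phi_{y-x+1/2}\big),$$
and give $e$ conductance $\tan\phi_e$ if it is horizontal, $\cot\phi_e$ if it is vertical.
These conductances are invariant under $\nu\Z^2$ and under $x\mapsto-x$. The edges on a column
$x\in\nu\Z$ have resistances $s_1,s_2,\ldots$. Let $Y=Y_{w,k}$ be the cylinder formed by the rows
$0\leq y\leq k\nu$, with $x$ taken modulo $2w\nu$.

\begin{lemma}\label{cyl}
$\displaystyle\lim_{w\to\infty}\lim_{k\to\infty}\delta(Y_{w,k})/k=0$.
\end{lemma}

This is a computation with an isoradial lattice, which we give in the appendix.

The cylinder $Y$ consists of two copies of a path $P$ (the columns $0$ and $w\nu$) joined by two
copies of a strip $S$. Here $S$ is the part of the lattice with $0\leq x\leq w\nu$ and
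$0\leq y\leq k\nu$, less the vertical edges of its first and last columns. By (\ref{Fprop}) and
concavity,
\begin{equation}\label{path}
\delta(P)=k\sum_{j=1}^\nu\big(F(1/s_j)+\log s_j\big)=k\sum_{j=1}^\nu F(s_j)\geq k\beta q/p.
\end{equation}
Define $Y'$ and $S'$ in the same way from the tiles along the right side.

Pile $k$ copies of the tiling on top of each other, and let $G_1,G_2$ be two copies of the
resulting network. Each has $\kappa(G)^k$ spanning trees. Let $H$ be obtained by joining the left
sides of $G_1$ and $G_2$ by $S$, and their right sides by $S'$. It is planar, since it can be
drawn on a cylinder with $G_2$ the mirror image of $G_1$. Let $H_1$ be obtained instead by
joining the left sides by two copies of $S$, and $H_2$ by joining the right sides by two copies
of $S'$.

By the matrix-tree theorem, $\kappa$ is the determinant of the Laplacian with one vertex
grounded. Eliminating the interior vertices of the strips, we get
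\begin{gather*}
\kappa(H)=dd'\det(\Delta+\Lambda+\Lambda'),\\
\kappa(H_1)=d^2\det(\Delta+2\Lambda),\qquad \kappa(H_2)=d'^2\det(\Delta+2\Lambda').
\end{gather*}
Here $\Delta$ is the Laplacian of $G_1\sqcup G_2$, the numbers $d,d'$ are the determinants of the
eliminated blocks, and $\Lambda,\Lambda'$ are the Schur complements of the Laplacians of $S,S'$.
Since $\log\det$ is concave on positive definite matrices,
\begin{equation}\label{avg}
0\leq2\delta(H)\leq\delta(H_1)+\delta(H_2).
\end{equation}

Next we compare $H_1$ with $Y$. Given a function on the left side of $G_1$, interpolate it
linearly to a function $\psi$ of the height, and give each vertex of $G_1$ the value of $\psi$ at
its height. A tile between heights $y$ and $y+s$ has energy
$(\psi(y+s)-\psi(y))^2\leq s\int_y^{y+s}\psi'^2$. As the width is $1$, the total is at most
$\int\psi'^2$, which is the energy of the given function on $P$. So the Schur complement of the
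Laplacian of $G_1$ onto its left side is at most the Laplacian of $P$, as a quadratic form.

Now eliminate from $H_1$ all vertices but those of the two left sides, and ground the bottom
vertex of the first. On the second, use as coordinates the differences from the value at the
bottom vertex, followed by this value. We find
$$\frac{\kappa(H_1)}{\kappa(G)^{2k}}=d^2\,\frac{\det\big((B\oplus B\oplus0)+M\big)}{(\det B)^2},$$
where $B$ is the Schur complement just discussed, grounded at the bottom, and $M\geq0$ depends
only on $S$. After eliminating the last coordinate, this becomes a positive constant times
$\det(I+N(B\oplus B)^{-1}N)$, with the constant and $N\geq0$ independent of $B$. It can only
decrease when $B$ is replaced by the grounded Laplacian of $P$, and it then equals
$\kappa(Y)/\kappa(P)^2$. In terms of defects,
$$\delta(H_1)-2k\delta(G)\leq\delta(Y)-2\delta(P).$$
The same argument applies to $H_2$. With (\ref{path}) and (\ref{avg}) we obtain
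$$0\leq4k\big(\delta(G)-\beta q/p\big)+\delta(Y)+\delta(Y').$$
Lemma \ref{cyl} now gives (\ref{long}), and so the first half of Theorem \ref{main}.

\section{Rectangles which attain the bound.}
A square grid has nearly the largest possible number of spanning trees, but the fraction
(\ref{kirch}) may be far from reduced. We will attach a few small networks to the grid so as to
make the numerator and denominator relatively prime.

Let $S(x/y)$ be the sum of the partial quotients of $x/y$. For relatively prime $x,y>0$ there is
a series-parallel network of $S(x/y)$ unit edges which has $x$ spanning trees, and $y$ spanning
trees once its terminals are identified. Indeed a single edge gives the pair $(1,1)$, and adding
an edge in parallel or in series changes $(x,y)$ to $(x+y,y)$ or $(x,x+y)$.

\begin{lemma}\label{sieve}
Let $k$ be large. Suppose we are given at most $k$ primes, and a forbidden residue class modulo
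each. Then there are a prime $y$, not among the given ones, and an integer $0<x<y$ in none of the
forbidden classes, with $S(x/y)=O(\log^5k)$.
\end{lemma}

\begin{proof}
Let $J$ be the least odd integer above $10\log k$, and take for $y$ a new prime between $k^{2J}$
and $2k^{2J}$. Let $\ell$ run over the given primes, so that $\sum1/\ell\leq\log(k+1)$.
Inclusion-exclusion, stopped at order $J$, shows that the number of permitted $x$ is at least
$$(y-1)\Big(\prod_\ell\big(1-\tfrac1\ell\big)-\frac{\log^{J+1}(k+1)}{(J+1)!}\Big)-(k+1)^J.$$
The fraction is at most $1/k$, and by Mertens' theorem the product is at least a constant times
$1/\log k$. So at least a constant times $y/\log k$ values of $x$ are permitted. On the other
hand Yao and Knuth \cite{YK} proved that $\sum_{x<y}S(x/y)=O(y\log^2y)$, which here is
$O(y\log^4k)$.
\end{proof}

Take the $n\times n$ grid, with $n$ large. Let $\Delta$ be its Laplacian and $v_1,\ldots,v_n$ its
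top row. Join each $v_j$ to a new vertex $b$ by an edge of conductance $t_j=x_j/y_j$. The
Laplacian grounded at $b$ is $M=\Delta+\sum t_jE_j$, where $E_j$ is the coordinate projection at
$v_j$. Let
$$R_n=y_1\cdots y_n\det M.$$
This is a polynomial with nonnegative integer coefficients, linear and homogeneous in each pair
$(x_j,y_j)$. If each new edge is replaced by the series-parallel network for $(x_j,y_j)$, then
$R_n$ counts the spanning trees of the resulting planar graph.

We claim that $R_n$ is primitive, that is, nonzero modulo every prime $\ell$. Choose the $t_j$ in
$\Z/\ell\Z$ so that the kernel of $M$ is as small as possible, and suppose that it contains
$z\neq0$. If $z$ vanished on the top row, the equations $Mz=0$ would make it vanish on each row in
turn. So $z(v_j)\neq0$ for some $j$. If $(M+E_j)z'=0$, pairing with $z$ gives $z'(v_j)=0$, and so
$Mz'=0$. Thus $M+E_j$ has a strictly smaller kernel than $M$, a contradiction.

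We now give values to $(x_n,y_n),\ldots,(x_2,y_2)$ in turn, with $S(x_j/y_j)=O(\log^5n)$, keeping
the polynomial primitive. Suppose that we have reached $R_j=x_jR+y_jR'$, with $j\geq2$.
The polynomials $R$ and $R'$ are linearly independent, since for positive values of the variables
$$\frac{\partial^2\log R_j}{\partial x_1\partial x_j}=-\frac{M^{-1}(v_1,v_j)^2}{y_1y_j}<0.$$
So their coefficients have a nonzero $2\times2$ minor $D$. The sum of the coefficients of $R_j$
counts the spanning trees of a graph with at most $3n^2$ edges. Hence $|D|\leq2^{6n^2}$, and $D$
has at most $6n^2$ prime factors.

Let $y$ be a prime not dividing $D$, and $0<x<y$. A prime which does not divide $D$ cannot divide
$xR+yR'$. A prime $\ell$ which divides $D$ can do so only if $x/y$ lies in one particular class
modulo $\ell$, because $R_j$ is primitive. In the proof of Lemma \ref{sieve} the prime $y$ is
chosen without reference to the forbidden classes, so we may fix $y$ first and then forbid the
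corresponding classes of $x$. This provides the required pair $(x_j,y_j)$.

We end with $R_1=Ax_1+By_1$, where $A,B>0$ are relatively prime. Put $x_1=y_1=1$ and $a=v_1$, and
call the resulting graph $G$. It has $m=2n^2+O(n\log^5n)$ edges. The numbers $p=\kappa(G)=A+B$ and
$q_0=\kappa(G_{ab})=A$ are relatively prime. Since $G$ contains the grid,
$\log p\geq(\beta-o(1))m$ by \cite{BP}.

The vertices $a$ and $b$ are adjacent, so by \cite{BSST} a current $p$ from $a$ to $b$ gives a
tiling of a $p\times q_0$ rectangle, whose tile sizes are the nonzero edge currents. These are
integers by Cramer's rule. For $q=q_0+jp$ we add $j\leq q/p$ squares of side $p$.
This proves the second half of Theorem \ref{main}.\hfill$\Box$

\section{A better lower bound for most rectangles.}\label{typical}
We show that a graph of small defect has nearly all its degrees equal to $4$, and that there are
few such graphs.

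\begin{lemma}\label{degrees}
Let $G$ be a connected plane graph with unit conductances, at least one edge, and no loops or
bridges. Then $\sum|\deg x-4|\leq3200\,\delta(G)$, where $x$ runs over the vertices and faces.
\end{lemma}

\begin{proof}
Among the vertices of degree $2$ or $3$ choose an independent set containing at least a quarter of
them. Eliminating one of these, of degree $d$, replaces its edges by $\binom d2$ edges of
conductance $1/d$. This keeps the network planar and divides $\kappa$ by $d$, so it lowers the
defect by
$$d\beta-\log d-\binom d2F(1/d)\geq d\beta-\log d-\frac{d-1}\pi>\frac1{100}.$$
By Theorem \ref{trees} there are at most $400\,\delta(G)$ vertices of degree $2$ or $3$. The dual
graph has the same defect, so the same holds for faces. Finally $\sum(\deg x-4)=-8$ by Euler's
formula, whence $\sum|\deg x-4|\leq2\sum\max\{4-\deg x,0\}$.
\end{proof}

Call a plane graph {\bf rooted} if one of its corners is marked.

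\begin{lemma}\label{count}
Let $m,s\geq1$ be integers. There are at most $2^{m+s}\binom{m+s}s$ pairs consisting of a rooted
plane graph with $m$ edges and $\sum|\deg x-4|\leq s$, and a spanning tree of it.
\end{lemma}

\begin{proof}
Walk around the tree from the root, visiting each corner once. Each step either follows an edge of
the tree or crosses another edge, and meets that edge for the first or the second time.
The sequence of these four kinds of steps determines the pair \cite{Mu}.

Each of the $m$ first meetings takes us to a new vertex or a new face. Record which of the two it
is, and its degree. This record determines the whole sequence. Indeed, the next step is a second
meeting with a tree edge exactly when the current vertex is not that of the root and all its
corners have been visited, and the same is true for the other edges and the current face.
There are at most $2^s\binom{m+s}s$ possible lists of degrees.
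\end{proof}

Now suppose that $Q/2<q\leq Q$ and that the $p\times q$ rectangle has a tiling by at most
$(\gamma+\eta)\log q$ squares. Add an edge $ab$ to its network, and root the result $G^+$ at the
corner preceding this edge at $a$. The rooted graph determines $q/p$. It has no loops, and no
bridges, since every tile lies on a descending path from $a$ to $b$. It has
$m\leq(\gamma+\eta)\log Q+1$ edges, and $\kappa(G^+)=\kappa(G)+\kappa(G_{ab})>Q/2$. Thus
$\delta(G^+)\leq\beta\eta\log Q+O(1)$.

By Lemma \ref{degrees} we may apply Lemma \ref{count} with $s=O(\eta\log Q+1)$. Since
$\gamma\log2<1.19$, for small enough $\eta$ there are $O(Q^{6/5})$ pairs of such a graph and a
spanning tree. Each graph occurs in more than $Q/2$ pairs, so there are $O(Q^{1/5})$ graphs.
Summing over dyadic ranges of $q$ proves Theorem \ref{most}.\hfill$\Box$

\section{Height functions.}\label{heights}
We turn to Theorem \ref{trees}. Write $c_e=\tan\theta_e$ with $0<\theta_e<\pi/2$, and put
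$$A=\kappa(G)\prod_e\cos\theta_e,\qquad \Psi^*=\sum_e\big(F(c_e)+\log\cos\theta_e\big).$$
We must show that $\log A\leq\Psi^*$.

The plan is as follows. For a large integer $L$ we construct numbers $Z_1,\ldots,Z_{L-1}\geq0$.
Up to errors which are small compared with $L$, we will have $\log Z_{L-1}\leq L\Psi^*$, and
$\log Z_K\geq K\Psi^*$ for a suitable $K$ with $K/L$ just below $1$. Between these two indices
the ratio $Z_{K+1}/Z_K$ is close to $A$. This forces $\log A\leq\Psi^*$.

The number $\kappa$ is multiplicative over the blocks of $G$, and the theorem holds for a loop or
a single edge by (\ref{Fprop}). So we assume that $G$ is $2$-connected, with no loops and at least
two edges, and is drawn on the sphere. Its barycentric subdivision $\Sigma$ is then a simplicial
complex. The vertices of $\Sigma$, which we call {\bf cells}, are the vertices, edges and faces of
$G$. Its triangles are the incident triples $T=(v,e,f)$, four for each edge $e$. From now on
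implied constants may depend on $G$ and the conductances.

Fix a vertex $v_0$ and a face $f_0$ incident to it. Let $\PP$ be the polytope of real functions
$h$ on the cells with $h(v_0)=0$ and
$$h(v)\leq h(e)\leq h(f)\leq h(v)+1\qquad\mbox{for each triangle }(v,e,f).$$
A point of $\PP$ is determined by the numbers
$$a_T(h)=h(e)-h(v),\qquad b_T(h)=h(f)-h(e).$$
A {\bf height function} is an integer point of $\PP$; for these, $(a_T,b_T)$ is $(0,0)$, $(1,0)$
or $(0,1)$. Its {\bf type} is $h(f_0)\in\{0,1\}$. (These are the usual height functions of the
dimer coverings of the cubic graph dual to $\Sigma$.)

For a set $C$ of cells let $\chi(C)$ be the Euler characteristic of the subcomplex of $\Sigma$
which it spans. If the cells are partitioned into sets $C_j$, and no triangle meets three of them,
then
\begin{equation}\label{euler}
\sum_j\chi(C_j)=2.
\end{equation}
To see this, charge half of each side to each of the two triangles containing it. A triangle then
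contributes $1-\frac32$ if it lies in one set, and $-\frac12$ otherwise. So the sum is the same as
for the trivial partition.

Put $\chi_0(C)=\chi(C)-|C\cap\{v_0,f_0\}|$. The difference $d=h-h'$ of two height functions
changes by at most $1$ along each side of $\Sigma$. So (\ref{euler}) applies to its level sets,
and $\sum_n\chi_0(\{d=n\})=0$. Define
$$\rho(h,h')=\sum_{n\in\Z}n\,\chi_0(\{h-h'=n\}).$$

\begin{lemma}\label{affine}
Let $\ell(h)=\sum_vh(v)-\sum_eh(e)+\sum_fh(f)-h(v_0)-h(f_0)$. Then
\begin{equation}\label{rho}
\rho(h,h')=\ell(h)-\ell(h')+\frac12\sum_T\big(a_T(h)b_T(h')-b_T(h)a_T(h')\big).
\end{equation}
\end{lemma}

\begin{proof}
Charge the sides to the triangles as before. A cell $x\neq v_0,f_0$ contributes $d(x)$ to $\rho$,
and a triangle contributes $-\frac12$ times the median of its three values of $d$. We claim that
this median is
$$d(e)-a_T(h)b_T(h')+b_T(h)a_T(h').$$
If the pairs $(a_T,b_T)$ for $h$ and $h'$ are equal, or one of them is $(0,0)$, then $d(v)$ or
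$d(f)$ equals $d(e)$. If they are $(1,0)$ and $(0,1)$, then $d(v)=d(f)=d(e)-1$. The last case is
symmetric. Since each $e$ is in four triangles, (\ref{rho}) follows.
\end{proof}

We use (\ref{rho}) to extend $\rho$ to $\PP\times\PP$. It is antisymmetric, and affine in each
variable. Define $\bar h\in\PP$ by
$$\bar h(v)=0,\qquad\bar h(e)=\frac12-\frac{\theta_e}\pi,\qquad\bar h(f)=\frac12,$$
and let $u$ be the linear function
$$u(h)=\frac12\sum_{T=(v,e,f)}\big(a_T(h)\log\cos\theta_e+b_T(h)\log\sin\theta_e\big).$$
For $\tau\in\{0,1\}$, $t\in[0,1]$ and $g\in\PP$ put
$$A_\tau(t,g)=\sum_{h\text{ of type }\tau}\exp\big(u(h)+i\pi t\rho(h,g)\big).$$
Spanning trees enter through the next lemma, which is a form of the expansion of Baxter, Kelland
and Wu \cite{BKW} with loop weight zero.

\begin{lemma}\label{bkw}
$|A_0(1,\bar h)|=|A_1(1,\bar h)|=A$.
\end{lemma}

\begin{proof}
For an edge $e$ let $v,v'$ be its ends, $f,f'$ its faces, and $\theta=\theta_e$. By (\ref{rho}),
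the term of $h$ is a fixed number of modulus $1$, times $\prod_v(-1)^{h(v)}\prod_f(-1)^{h(f)}$,
times the product over $e$ of
$$(-1)^{h(e)}\big(e^{i\theta}\cos\theta\big)^{2h(e)-h(v)-h(v')}
\big(-ie^{i\theta}\sin\theta\big)^{h(f)+h(f')-2h(e)}.$$
Sum this factor over $h(e)$. Up to symmetry and a common shift, the values at $v,v';f,f'$ are
$(0,0;0,0)$, $(0,0;0,1)$, $(-1,0;0,0)$ or $(0,0;1,1)$. The sums are respectively $1$,
$-ie^{i\theta}\sin\theta$, $e^{i\theta}\cos\theta$ and $-e^{2i\theta}$. In every case the sum is
$$e^{i\theta}\Big(-i\sin\theta\,(-1)^{h(v)}\one_{h(v)=h(v')}
+\cos\theta\,(-1)^{h(f)}\one_{h(f)=h(f')}\Big).$$

Expand the product over $e$, and let $S$ be the set of edges where the first term is chosen.
Consider the components of the spanning subgraph $S$ of $G$, and those of the complementary
subgraph of the dual. The function $h$ must be constant on each of them. Call a component of
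$G$ and a dual component adjacent if they contain an incident vertex and face; by the Jordan curve
theorem this makes the components into a tree. The remaining conditions are that $h(v_0)=0$, that
$h(f_0)=\tau$, and that the height of a dual component exceeds that of each neighbor by $0$ or $1$.
A component of height $n$ with $r$ vertices and $r'$ edges carries the sign $(-1)^{n(r+r')}$.

If there are three or more components, some leaf of the tree contains neither $v_0$ nor $f_0$,
since the components of these two are adjacent. A leaf has no cycle, so its $r+r'$ is odd, and its
two possible heights cancel. If there are just two components then $S$ is a spanning tree, $h$ is
determined, and both $|S|$ and the sign are independent of $S$. So up to a factor of modulus $1$ we
are left with the sum over spanning trees of $\prod_{e\in S}\sin\theta_e\prod_{e\notin S}\cos\theta_e$,
which is $A$.
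\end{proof}

\section{Stacks of height functions.}
Let $L$ be an integer so large that $|h-h'|<L/2$ for all height functions $h,h'$. Put
$\zeta=e^{i\pi/L}$ and $[z]=\sin(\pi z/L)$. A {\bf stack} is a sequence $\hh=(h_1,\ldots,h_K)$ of
height functions. For $\lambda\in\C^K$ its {\bf weight} is
$$U(\hh,\lambda)=\prod_{j<k}\ \prod_{n\in\Z}\,[\lambda_k-\lambda_j+n]^{\chi_0(\{h_k-h_j=n\})}.$$
For each pair $j,k$ the exponents add up to zero. So $U$ has period $L$ in each $\lambda_j$, and is
unchanged when the pairs $(h_j,\lambda_j)$ are permuted. For $\lambda\in\Z^K$, we say that $\hh$
has a {\bf collision} at the cell $x$ if two of the numbers $\lambda_j+h_j(x)$ are congruent modulo
$L$.

Fix types $\tau_1,\ldots,\tau_K$ and an integer function $\sigma$ on the cells, with
$\sigma(f_0)=\sum\tau_j$. In this section all stacks have these types and satisfy $\sum h_j=\sigma$.
Let
$$W_K(\sigma)=\sum_\hh\prod_{j<k}\zeta^{\rho(h_k,h_j)}.$$

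\begin{lemma}\label{stack}
{\rm(a)} $\sum_\hh U(\hh,\lambda)=W_K(\sigma)$ identically in $\lambda$. In particular
$W_K(\sigma)$ does not depend on the order of the types.

{\rm(b)} Let $1\leq\lambda_1<\cdots<\lambda_K\leq L$ be integers such that the numbers
$\lambda_j+\tau_j$ are distinct modulo $L$. Then the stacks without collisions have positive
weights, and the sum of these weights is $W_K(\sigma)$.
\end{lemma}

\noindent{\bf Remark.} The sum $W_K$ is a version, with one edge cut, of the graph polynomial of
Murakami, Ohtsuki and Yamada \cite{MOY}, in the form given by Robert \cite{Ro}. Part (b) is the
kind of restriction at a root of unity which is familiar from face models \cite{JMO}. We give a
direct proof, modelled on the cancellation of poles in the foam evaluation of Robert and Wagner
\cite{RW}.
\medskip

\begin{proof}
Let $X$ be a set of cells containing $v_0$ and $f_0$. Let $U_X(\lambda)$ be the sum of the weights
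of the stacks which take some prescribed values on $X$. Its poles lie on hyperplanes on which
$\lambda_k-\lambda_j+n\in L\Z$, with $|n|<L/2$. We examine it near a generic point of one of these.
By symmetry and periodicity we may take the hyperplane to be $z=0$, where
$z=\lambda_2-\lambda_1+n$.

For each stack let $C=\{h_2-h_1=n\}$. The set $C\cap X$ is the same for all the stacks in the sum.
Those with $C$ empty have no pole at our point. We claim that if $X\setminus C$ is connected or
empty, the sum over the others has order in $z$ at least
\begin{equation}\label{order}
2-|C\cap\{v_0,f_0\}|-\one_{X\not\subset C}.
\end{equation}

Suppose $C$ is not empty. Each component $D$ of its complement spans a connected proper subcomplex
of the sphere, so $\chi(D)\leq1$. Call $D$ {\bf free} if $\chi(D)=1$ and $D\cap X=\emptyset$, and
let $N$ be the number of free components. At most one component meets $X$, so by (\ref{euler})
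\begin{equation}\label{free}
2=\chi(C)+\sum_D\chi(D)\leq\chi(C)+N+\one_{X\not\subset C}.
\end{equation}
To {\bf switch} a free component $D$ is to replace $(h_1,h_2)$ by $(h_2-n,h_1+n)$ on $D$. Every
simplex which meets $D$ lies in $D\cup C$, and on $C$ the two pairs agree. So the result is again a
stack, with the same sum, the same $C$ and the same values on $X$. The switches group the stacks
into classes of size $2^N$.

Now write the weight as
$$U(\hh,\lambda)=\prod_{j<k}\ \prod_\xi\,\big[\lambda_k-\lambda_j+(h_k-h_j)(\xi)\big]^{(-1)^{\dim\xi}},$$
where $\xi$ runs over the simplices, other than the two points $v_0$ and $f_0$, on which $h_k-h_j$
is constant. Let $U_D$ be the product of all the factors whose simplex meets $D$. No simplex meets
two components, so
$$U=[z]^{\chi_0(C)}\,U_0\prod_{D\text{ free}}U_D,$$
where $U_0$ and the $U_D$ are holomorphic near our point. Switching $D$ changes only $U_D$, say to
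$U_D'$.

When $z=0$ the switch exchanges the functions $\lambda_1+h_1$ and $\lambda_2+h_2$ on $D\cup C$.
It therefore exchanges the factors of $U_D$ for the pairs $(1,k)$ and $(2,k)$, and changes the sign
of each factor for the pair $(1,2)$. The exponents of the latter add up to
$$\sum_{n'}\chi\big(D\cap\{h_2-h_1=n'\}\big)=\chi(D)=1.$$
(For the first equality apply (\ref{euler}) to $D$ and its complement, and then again with $D$ cut
into level sets.) Hence $U_D+U_D'$ vanishes when $z=0$. The sum over a class is
$[z]^{\chi_0(C)}U_0\prod(U_D+U'_D)$, which has order at least $\chi_0(C)+N$. With (\ref{free}) this
proves the claim.

For (a), take $X=\{v_0,f_0\}$. These cells are adjacent, so the claim applies, and (\ref{order}) is
never negative. Thus $U_X$ is regular at the generic points of each hyperplane, and so it is
entire. As a function of one $\lambda_j$, the others being generic, it is periodic and stays
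bounded as ${\rm Im}\,\lambda_j\to\pm\infty$. So it is constant. To find its value let
$\lambda_j=-ijy$ with $y\to+\infty$. For $j<k$ we have
$[\lambda_k-\lambda_j+n]/[\lambda_k-\lambda_j]\to\zeta^n$, and the limit is $W_K(\sigma)$.

For (b), consider first a stack without collisions. For $j<k$ the integer
$\lambda_k-\lambda_j+h_k-h_j$ lies strictly between $0$ and $L$ at $v_0$, changes by at most $1$
between adjacent cells, and is never a multiple of $L$. So it lies strictly between $0$ and $L$
everywhere, and the weight is regular and positive at $\lambda$.

List the cells as $x_1=v_0,\ x_2=f_0,\ x_3,\ldots$ so that each initial segment is connected. Group
the remaining stacks according to the first cell $x_r$ with a collision, and their values on
$X=\{x_1,\ldots,x_r\}$. By hypothesis $r\geq3$. The sum over a group is a function $U_X$ as above.
For every one of our hyperplanes through $\lambda$ we have $C\cap X\subset\{x_r\}$, so the claim
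applies and (\ref{order}) equals $1$. Hence $U_X$ is holomorphic near $\lambda$. For the hyperplane
of a pair which collides at $x_r$, the set $C$ is nonempty for all stacks in the group, and so
$U_X$ vanishes on this hyperplane. Thus $U_X(\lambda)=0$, and (b) follows from (a).
\end{proof}

\section{The weight of a tall stack.}
A {\bf profile} is a step function $x\mapsto g_x$ from a finite union of arcs
$\Omega\subset\R/\Z$ to the set of height functions. Put
$$\E(g)=\int_\Omega u(g_x)\,dx+\frac12\int_\Omega\int_\Omega\pi\cot\pi(x-y)\,\rho(g_x,g_y)\,dx\,dy.$$
The double integral converges absolutely, since $\rho(h,h)=0$. We will use the following
continuity property. If two profiles differ only on an arc $I$ of length $s$, on which each is
constant or undefined, then their values of $\E$ differ by $O(s\log(2/s))$. Indeed this bounds the
integral of $|\cot\pi(x-y)|$ over $x\in I$, $y\notin I$.

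\begin{lemma}\label{approx}
Let $\lambda$ be as in Lemma \ref{stack}(b), and let $\hh$ have no collisions. Let $g$ be the
profile equal to $h_j$ on $I_j=[(\lambda_j-1)/L,\lambda_j/L)$ for each $j$. If the circle can be
cut into $J$ arcs on each of which $g$ is constant or undefined, then
$$\log U(\hh,\lambda)+\sum_ju(h_j)=L\,\E(g)+O(J\log L).$$
\end{lemma}

\begin{proof}
The terms in $u$ agree, and pairs with $h_j=h_k$ contribute to neither side. For another pair $j<k$
let $z=\lambda_k-\lambda_j$ and $r=\min\{z,L-z\}$. The numbers $z+n$ which occur in $U$ lie in
$[1,L-1]$ and have $n=O(1)$. So the second derivative of $\log[\,\cdot\,]$ is $O(r^{-2})$ between
$z$ and $z+n$, and the pair contributes to $\log U$
$$\rho(h_k,h_j)\,\frac\pi L\cot\frac{\pi z}L+O(r^{-2})
=L\,\rho(h_k,h_j)\int_{I_k}\int_{I_j}\pi\cot\pi(x-y)\,dy\,dx+O(r^{-2}).$$
For each $r$ there are at most $Jr$ such pairs, so the errors add up to $O(J\log L)$.
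\end{proof}

For $a,b\geq0$ with $a+b\leq1$, and for $h\in\PP$, let
$$V(a,b)=\int_0^a\log\frac{\sin\pi(x+b)}{\sin\pi x}\,dx,\qquad
\Psi(h)=u(h)+\frac12\sum_TV\big(a_T(h),b_T(h)\big).$$
Both functions are continuous. ($V$ is the entropy of lozenge tilings; compare \cite{CoKP}.)

\begin{lemma}\label{max}
The maximum of $\Psi$ on $\PP$ is $\Psi^*$, and it is attained only at $\bar h$.
\end{lemma}

\begin{proof}
Let $c=1-a-b$. In the interior of the triangle the partial derivatives of $V$ are
$\log(\sin\pi c/\sin\pi a)$ and $\log(\sin\pi c/\sin\pi b)$, and its Hessian is
$$-\pi\begin{pmatrix}\cot\pi a+\cot\pi c&\cot\pi c\\ \cot\pi c&\cot\pi b+\cot\pi c\end{pmatrix}.$$
This has negative diagonal entries and determinant $\pi^2$, so it is negative definite. Therefore
$V(a,b)+a\log\cos\theta+b\log\sin\theta$ attains its maximum only at its critical point
$(a,b)=(\frac12-\frac\theta\pi,\frac\theta\pi)$, which is the value of $(a_T,b_T)$ at $\bar h$.
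There $V=-\frac1\pi\int_0^\theta\log\tan x\,dx$. So the four triangles at an edge contribute
$$\log\cos\theta+\frac2\pi\Big(\theta\log\tan\theta-\int_0^\theta\log\tan x\,dx\Big)
=\log\cos\theta+F(\tan\theta),$$
as one sees on integrating by parts.
\end{proof}

Let $g^*$ be the profile $g^*_x=\lfloor\bar h+x\rfloor$, $0\leq x<1$. Its values lie in $\{0,1\}$
and increase with $x$, its mean is $\bar h$, and $g^*_x$ has type $1$ exactly when $x\geq\frac12$.

\begin{lemma}\label{circle}
If a profile $g$ is defined on the whole circle and has mean $\bar g$, then $\E(g)\leq\Psi(\bar g)$.
Moreover $\E(g^*)=\Psi^*$.
\end{lemma}

\begin{proof}
Substitute (\ref{rho}) in $\E(g)$. The terms in $\ell$ give zero, because the cotangent is odd and
periodic. A triangle $T$ gives half of
\begin{equation}\label{hilbert}
\int_I\int_{I'}\pi\cot\pi(x-y)\,dy\,dx,
\end{equation}
where $I=\{x:a_T(g_x)=1\}$ and $I'=\{x:b_T(g_x)=1\}$. These sets are disjoint, of measures
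$a=a_T(\bar g)$ and $b=b_T(\bar g)$. If they are arcs, and $I$ begins where $I'$ ends, then
(\ref{hilbert}) equals $V(a,b)$. This is the case for $g^*$. It remains to show that
(\ref{hilbert}) is always at most $V(a,b)$, and we may assume that $a,b>0$. The following argument
goes back to Stein and Weiss \cite{SW}.

Let $I'$ consist of $r$ arcs $[\alpha_j,\alpha'_j]$. Off $I'$ the inner integral is $\log\varphi(x)$,
where
$$\varphi(x)=\prod_j\frac{\sin\pi(x-\alpha_j)}{\sin\pi(x-\alpha'_j)}
=e^{i\pi b}\prod_j\frac{e^{2\pi ix}-e^{2\pi i\alpha_j}}{e^{2\pi ix}-e^{2\pi i\alpha'_j}}.$$
On each of the $r$ gaps of $I'$ the function $\varphi$ decreases from $\infty$ to $0$. So for
$\mu>0$ the equation $\varphi=\mu$ has one root $x_j$ in the gap which follows $\alpha_j'$, and
$\{\varphi>\mu\}\setminus I'$ has measure $m_\mu=\sum(x_j-\alpha'_j)\in(0,1)$. The equation is
polynomial of degree $r$ in $e^{2\pi ix}$, and taking the product of its roots gives
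$$e^{2\pi im_\mu}=\frac{e^{-i\pi b}-\mu}{e^{i\pi b}-\mu}.$$
So the distribution of $\varphi$ off $I'$ depends only on $b$. It is thus the distribution of the
decreasing function $\sin\pi(x+b)/\sin\pi x$ on $(0,1-b)$. The integral of $\log\varphi$ over a set
of measure $a$ is therefore at most $V(a,b)$.
\end{proof}

On a part of the circle we can do proportionally as well, by running through $g^*$ many times.

\begin{lemma}\label{repeat}
Let $0<t<1$, and let $g^n$ be the profile on $[0,t)$ given by $g^n_x=g^*_{nx/t\bmod1}$. Then
$\E(g^n)\to t\Psi^*$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The term in $u$ is $t\,u(\bar h)$. The function $R(x,y)=\rho(g^*_x,g^*_y)$ is doubly periodic and
antisymmetric, so it has mean zero. Since $\pi\cot\pi z-1/z$ is continuous on $[-t,t]$, we may
replace $\pi\cot\pi(x-y)$ by $1/(x-y)$ in $\E(g^n)$, with an error which tends to zero. After
rescaling, the second term of $\E(g^n)$ then becomes
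$$\frac t2\sum_{|j|<n}\Big(1-\frac{|j|}n\Big)\int_0^1\int_0^1\frac{R(x,y)}{x-y+j}\,dx\,dy.$$
Now $\sum_j1/(z+j)=\pi\cot\pi z$, and the symmetric partial sums of the terms with $|j|\geq2$
converge uniformly for $|z|\leq1$. So $\E(g^n)\to t\,\E(g^*)=t\Psi^*$.
\end{proof}

\section{Proof of Theorem \protect\ref{trees}.}\label{final}
For $1\leq K<L$ let
$$Z_K=\sum_\sigma W_K(\sigma)\,e^{u(\sigma)},$$
where $\sigma$ runs over the sums of $K$ height functions with $\sigma(f_0)=\lfloor K/2\rfloor$.
There are $L^{O(1)}$ terms. We need three facts about these numbers.

\medskip\noindent{\bf A recursion.}
Let $\tau=\lfloor(K+1)/2\rfloor-\lfloor K/2\rfloor$. By Lemma \ref{stack}(a) we may compute
$Z_{K+1}$ from stacks whose last member $h$ has type $\tau$. If the other members have sum
$\sigma$, then $\sum_j\rho(h,h_j)=K\rho(h,\sigma/K)$ by Lemma \ref{affine}. Hence
\begin{equation}\label{rec}
Z_{K+1}=\sum_\sigma W_K(\sigma)\,e^{u(\sigma)}\,A_\tau(K/L,\sigma/K).
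\end{equation}

\medskip\noindent{\bf An upper bound.}
Put the types in increasing order and apply Lemma \ref{stack}(b) with $\lambda_j=j$. A stack
without collisions has $h_1\leq\cdots\leq h_K$. So there are $L^{O(1)}$ such stacks, and Lemma
\ref{approx} applies to each with $J=O(1)$. Its profile is undefined on an arc of length $s=1-K/L$.
Extend it by a constant there. This changes $\E$ by $O(s\log(2/s))$, and the mean of the new
profile is $\sigma/K+O(s)$. By Lemma \ref{circle} and the uniform continuity of $\Psi$,
\begin{equation}\label{up}
0\leq W_K(\sigma)\,e^{u(\sigma)}\leq L^{O(1)}\exp\Big(L\,\Psi(\sigma/K)+L\,\omega(1-K/L)\Big),
\end{equation}
where $\omega$ is an increasing function, independent of $L$, with $\omega(s)\to0$ as $s\to0$.

\medskip\noindent{\bf A lower bound.}
Fix $0<t<1$ and $\epsilon>0$. We claim that for all large $L$ there is a $K_0\geq tL$, with
$K_0/L\to t$, such that
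\begin{equation}\label{down}
Z_{K_0}\geq\exp\big(L(t\Psi^*-\epsilon)\big).
\end{equation}
By Lemma \ref{repeat} we can fix $n$ with $\E(g^n)>t\Psi^*-\epsilon$. Let $r=\lceil tL/(2n)\rceil$
and $K_0=2rn$. This time let $\lambda$ list the integers from $1$ to $n(2r+1)$ which are not
multiples of $2r+1$. They form $n$ blocks of length $2r$, and on each block we place the height
functions $g^*_{j/(2r)}$, $0\leq j<2r$, in order. Half of the members of this stack have type $1$.
At every cell the numbers $\lambda_j+h_j$ increase strictly, thanks to the gaps between the blocks,
and they lie in $[1,L]$ when $L$ is large. So there are no collisions.

By Lemma \ref{stack}(b) the weight of this one stack is a lower bound for the corresponding
$W_{K_0}(\sigma)$, and the other terms of $Z_{K_0}$ are nonnegative. The profile of the stack has a
bounded number of steps, and differs from $g^n$ on a bounded number of arcs whose lengths tend to
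zero. Lemma \ref{approx} and the continuity of $\E$ give (\ref{down}).
\medskip

Now let $0<A'<A$. By Lemma \ref{bkw} there are complex numbers $z_0,z_1$ of modulus $1$, an open
neighborhood $\mathcal N$ of $\bar h$ in $\PP$, and $s_0\in(0,1)$ such that
\begin{equation}\label{near}
{\rm Re}\big(z_\tau A_\tau(t',g)\big)\geq\frac{A+A'}2\qquad\mbox{for }g\in\mathcal N,\ \
1-s_0\leq t'\leq1,\ \ \tau=0,1.
\end{equation}
By Lemma \ref{max} there is a $\mu>0$ such that $\Psi\leq\Psi^*-3\mu$ outside $\mathcal N$. Fix
$s\in(0,s_0)$ so small that
$$\omega(s)+s|\Psi^*|+s|\log A'|<\mu.$$
Take $t=1-s$ and any $\epsilon\in(0,\mu)$ in (\ref{down}). We claim that, for large $L$,
\begin{equation}\label{grow}
Z_K\geq(A')^{K-K_0}Z_{K_0}\qquad(K_0\leq K<L).
\end{equation}

Suppose this holds for some $K<L-1$. Then
$$Z_K\geq\exp\big(L(\Psi^*-s|\Psi^*|-s|\log A'|-\mu)\big).$$
By (\ref{up}), the terms of $Z_K$ with $\sigma/K\notin\mathcal N$ therefore make up a fraction at
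most $L^{O(1)}e^{-\mu L}$ of the total, uniformly in $K$. All the terms are nonnegative, and
$A_\tau$ is bounded. So (\ref{rec}) and (\ref{near}) give
$$Z_{K+1}\geq{\rm Re}(z_\tau Z_{K+1})\geq A'Z_K$$
when $L$ is large. This proves (\ref{grow}) by induction.

Finally, $\log Z_{L-1}\leq L\Psi^*+o(L)$ by (\ref{up}). Compare this with (\ref{down}) and
(\ref{grow}), divide by $L$, and let $L\to\infty$. We get
$$(1-s)\Psi^*-\epsilon+s\log A'\leq\Psi^*.$$
Since $\epsilon$ can be taken arbitrarily small with $s$ fixed, $\log A'\leq\Psi^*$. Letting
$A'\to A$ proves Theorem \ref{trees}.\hfill$\Box$

\section{Problems}
\begin{prob}
What is the least $C$ such that every $p\times q$ rectangle can be tiled by
$q/p+(C+o(1))\log p$ squares?
\end{prob}

This is the remaining half of Problem 1 of \cite{K1}. We know from Theorem \ref{most} that
$C>\gamma$, but we have made no effort to get a good value of $\eta$. One can also ask whether
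the least number of tiles, divided by $\log q$, converges in probability for a random pair
$p<q\leq Q$.

\begin{prob}
How small can the defect of a planar graph with $m$ unit edges be?
\end{prob}

For square grids the boundary produces a defect of order $\sqrt m$. Quadrangulations of the sphere
with only a few vertices of degree other than $4$ may do much better.

\section{Appendix}
Here we prove Lemma \ref{cyl}. Write the conductances of the lattice as $c_e=\tan\theta_e$, so that
$\theta_e=\phi_e$ for horizontal edges and $\theta_e=\pi/2-\phi_e$ for vertical ones. Around any
vertex or face of $\Z^2$, the two horizontal edges have the same sum of $\phi_e$ as the two
vertical edges. Replace each edge by a unit rhombus with angles $2\theta_e$ at its ends. The angles
then add up to $2\pi$ at each vertex and each face, so the rhombi tile the plane periodically.
In other words the lattice is isoradial, with its critical conductances. For such a lattice Kenyon
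\cite{K2} showed that the effective resistance $r_e$ between the ends of an edge satisfies
\begin{equation}\label{iso}
c_er_e=2\theta_e/\pi.
\end{equation}

Let $D(x,y)$ be the determinant of the Laplacian on the functions which are multiplied by
$e^{2\pi ix}$ and $e^{2\pi iy}$ under translation by $(\nu,0)$ and $(0,\nu)$. It is a nonnegative
trigonometric polynomial. Comparing with unit conductances shows that it lies between two positive
multiples of the squared distance from $(x,y)$ to $\Z^2$. So $\partial_x\log D$ is at most a
constant over this distance in absolute value, and is integrable. Hence the periodic function
$$f(x)=\int_0^1\log D(x,y)\,dy$$
is absolutely continuous.

Let $\Phi$ be the sum of $F(c_e)$ over the $2\nu^2$ edges of a fundamental domain. We claim that
$\int_0^1f=\Phi$. When all $\phi_j$ equal $\pi/4$, both sides are $2\nu^2\beta$, the classical
value for the square lattice \cite{BP}. Move the $\phi_j$ linearly from $\pi/4$ to their given
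values; the lattice stays isoradial. The derivative of $\log D$ with respect to $\log c_e$ (all
translates of $e$ varying together) lies in $[0,1]$, and by Fourier inversion its integral is
$c_er_e$. By (\ref{iso}) this equals $c_eF'(c_e)$, the corresponding derivative of $\Phi$. This
proves the claim.

Fix $w$. Delete the horizontal edges in the top row of $Y_{w,k}$ and identify this row with the
bottom one, to get a torus. Each deletion changes $\kappa$ by a bounded factor. Each identification
multiplies it by an effective resistance, which lies between a positive constant and $O(k)$. So
$\log\kappa$ changes by $O(\log k)$. By the matrix-tree theorem on the torus,
$$\log\kappa(Y_{w,k})=\sum_{(j,l)\neq(0,0)}\log D\Big(\frac j{2w},\frac lk\Big)+O(\log k),$$
where $0\leq j<2w$ and $0\leq l<k$. For each $j$ the sum over $l$, divided by $k$, tends to
$f(j/2w)$. For $j=0$ this is because $D(0,y)/|1-e^{2\pi iy}|^2$ is continuous and positive, and
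$\prod_{l\neq0}|1-e^{2\pi il/k}|=k$. The sum of $F(c_e)$ over $Y_{w,k}$ is $2wk\Phi+O(1)$.
Therefore
$$\lim_{k\to\infty}\frac{\delta(Y_{w,k})}k=2w\int_0^1f-\sum_{j=0}^{2w-1}f\Big(\frac j{2w}\Big)
=-\int_0^1f'(x)\Big(\{2wx\}-\frac12\Big)dx,$$
where $\{\cdot\}$ is the fractional part. Since $f'$ is integrable, this tends to zero as
$w\to\infty$, by the Riemann--Lebesgue lemma.\hfill$\Box$

\end{document}
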